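\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\ee}{\mathbf e}
\newcommand{\wh}{\widehat}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Noncommutative sparse ergodic averages]{Noncommutative Ergodic Averages along Sparse Sequences at the $L^1$ Endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
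We prove weak type $(1,1)$ maximal inequalities and individual ergodic theorems along sequences of density zero, for trace-preserving automorphisms of arbitrary semifinite von Neumann algebras. The sequences are $\lfloor n^c\rfloor$ with $1<c<39/29$, explicit sequences of size $n^d$ for every integer $d\geq2$, and random sequences of density $m^{-\alpha}$ with $\alpha<1/2$. To our knowledge, these are the first noncommutative $L^1$ ergodic theorems along such sequences.

We also enlarge the known ranges for measure-preserving systems. For $\lfloor n^c\rfloor$ the previous range was $c<7/6$. For random sequences we replace LaVictoire's condition $\alpha<1/2$ by $\alpha<2/3$, and so reach random sequences much sparser than the squares.

Like Lai and Liu, we subtract a smooth average, compress by Cuculescu projections, and estimate the remainder in $L^2$. Positivity of the trace then controls the off-diagonal terms without any regularity of the kernel.
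\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

\subsection{Background and motivation}
Noncommutative ergodic theory studies time averages in a von Neumann algebra $\M$ with a normal semifinite faithful trace $\tau$. Level sets are replaced by projections, and almost everywhere convergence is replaced by bilaterally almost uniform (b.a.u.) convergence. Yeadon \cite{Yea} proved the maximal and individual ergodic theorems in $L^1(\M)$, and Junge and Xu \cite{JX} developed the theory in $L^p(\M)$.

Averages along sparse sequences have been treated only recently. Chen, Hong and Wang \cite{CHW} obtained a maximal inequality along powers for a range of $p$. Hong and Wang \cite{HW} treated the primes, Hong, Li, Ricard and Wang \cite{HLRW} treated integer polynomials, and Le Merdy and Zadeh \cite{LZ} treated random sequences. These results concern $p>1$. The noncommutative form of a question of Rosenblatt and Wierdl \cite{RW} has, as far as we know, remained open: does the $L^1$ ergodic theorem hold, for all trace-preserving automorphisms, along some sequence whose gaps tend to infinity?

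Endpoint estimates in this setting usually come from the noncommutative Calder\'on--Zygmund decomposition, which is built on Cuculescu projections \cite{Cuc,Par}. Its off-diagonal terms are classically absent, and they are normally handled through regularity of the kernel \cite{CCP,HWWX,Par}. In their work on averages over submanifolds, Lai and Liu \cite{LL} subtract a smooth average and control the off-diagonal good terms in $L^2$ by Fourier decay; see \cite{Lai} for related arguments with rough kernels. They apply this to regularized averages. We use a similar $L^2$ estimate for sums of widely separated point masses, which have no regularity at all.

\subsection{Classical averages and arithmetic setting}
An increasing sequence $(a_n)$ of positive integers is \emph{$L^1$-good} if $N^{-1}\sum_{n\leq N}f\circ T^{a_n}$ converges almost everywhere for every measure-preserving system and every integrable $f$. Rosenblatt and Wierdl conjectured that no such sequence has gaps tending to infinity. Buczolich \cite{Buc} disproved this. On the other hand, the squares are not $L^1$-good \cite{BM}, although they are good in $L^p$ for $p>1$ \cite{Bou2}.

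Three families have been studied since then.

The first is $a_n=\lfloor n^c\rfloor$. It was shown to be $L^1$-good for $1<c<1.001$ by Urban and Zienkiewicz \cite{UZ}, for $c<30/29$ by Mirek \cite{Mir}, and for $c<7/6$ by Krause and Sun \cite{KS}.

The second consists of Christ's sequences \cite{Chr2}, which have size $n^d$ and are built from the moment curve over finite fields.

The third is random. Let $X_m$, $m\geq1$, be independent $\{0,1\}$-valued variables with $\E X_m=m^{-\alpha}$, and list $\{m:X_m=1\}$ in increasing order. We call this the \emph{random sequence of exponent $\alpha$}. Almost surely $a_n\approx n^{1/(1-\alpha)}$. Bourgain \cite{Bou1} proved the $L^p$ theorem for $p>1$ and all $0<\alpha<1$. LaVictoire \cite{LaV} proved the $L^1$ theorem for $\alpha<1/2$, which stops just short of the density of the squares. The same restriction appears in \cite{KS}.

The ranges $c<7/6$ and $\alpha<1/2$ are the largest that we know in the literature.

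\subsection{Notation and main results}
Let $\A=\ell^\infty(\Z)\overline\otimes\M$, with trace $\Tr=\sum_\Z\otimes\,\tau$. Given $(a_n)$, put
\[
M_Nf(x)=\frac1N\sum_{n=1}^Nf(x-a_n),\qquad f\in L^1(\A).
\]
We say that $(a_n)$ is \emph{of weak type $(1,1)$ on $\M$} if, for every $f\in L^1(\A)$ and $\lambda>0$, there is a projection $e\in\A$ such that
\begin{equation}\label{eq:weak}
\sup_{N\geq1}\|eM_N(f)e\|_\infty\leq\lambda,\qquad \Tr(1-e)\leq C\lambda^{-1}\|f\|_1 .
\end{equation}
In all our results, $C$ depends only on the sequence.

\medskip
\noindent\textbf{(A) Deterministic sequences.}

\begin{theorem}\label{thm:power}
Let $1<c<39/29$. Then $a_n=\lfloor n^c\rfloor$ is of weak type $(1,1)$ on every $\M$.
\end{theorem}

\begin{theorem}\label{thm:weil}
For each integer $d\geq2$, the sequence constructed in Section \ref{sec:weil} satisfies $a_n\approx n^d$ and is of weak type $(1,1)$ on every $\M$.
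\end{theorem}

Theorem \ref{thm:weil} is the operator-valued form of Christ's theorem \cite{Chr2}.

\medskip
\noindent\textbf{(B) Random sequences.}

\begin{theorem}\label{thm:random}
Almost surely, the random sequence of exponent $\alpha$ is of weak type $(1,1)$
\begin{enumerate}
\item[(a)] on every $\M$, if $0<\alpha<1/2$;
\item[(b)] on every commutative $\M$, if $1/2\leq\alpha<2/3$.
\end{enumerate}
\end{theorem}

\medskip
\noindent\textbf{(C) Ergodic applications and b.a.u.\ convergence.}
Let $T$ be a trace-preserving $*$-automorphism of $\M$, and set
\[
A_Nx=\frac1N\sum_{n=1}^NT^{a_n}x,\qquad C_Nx=\frac1N\sum_{n=1}^NT^nx .
\]
For $x\in L^1(\M)$, Yeadon's theorem says that $C_Nx$ converges b.a.u. We denote the limit by $F(x)$.

\begin{theorem}\label{thm:ergodic}
Let $(a_n)$ and $\M$ be as in Theorem \ref{thm:power}, \ref{thm:weil} or \ref{thm:random}. In the random case, the exceptional null set does not depend on $(\M,\tau,T)$. For $x\in L^1(\M)$ and $\lambda>0$, there is a projection $e\in\M$ with
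\[
\sup_N\|eA_N(x)e\|_\infty\leq\lambda,\qquad\tau(1-e)\lesssim\lambda^{-1}\|x\|_1 .
\]
Moreover, $A_Nx\to F(x)$ b.a.u.\ as $N\to\infty$.
\end{theorem}

Since the gaps of $\lfloor n^c\rfloor$ tend to infinity, this answers the question above. Taking $\M$ commutative, and passing to the natural extension of a non-invertible system, gives the following.

\begin{corollary}
The sequence $\lfloor n^c\rfloor$ is $L^1$-good for $1<c<39/29$. The random sequence of exponent $\alpha$ is almost surely $L^1$-good for $0<\alpha<2/3$.
\end{corollary}

We do not claim that these ranges are optimal. We do not decide the cases of non-integer $c\geq39/29$ or of $\alpha\geq2/3$. Nor do we know whether Theorem \ref{thm:random}(b) holds for noncommutative $\M$.

\subsection{Proof ideas and noncommutative difficulties}
Consider a block of about $N$ terms in an interval of length $L$, and let $\nu$ be its normalized counting measure minus a smooth average. We cut $f\geq0$ at height $N$. The large part is removed by a support projection, and the small part is estimated through the autocorrelation of $\nu$. In the scalar case this method goes back to Fefferman \cite{Fef} and Christ \cite{Chr1}, and it is used in \cite{Chr2,LaV,UZ}.

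As in \cite{LL}, we compress by Cuculescu projections before taking the $L^2$ norm. However, we do not split the compressed function into good and bad terms. Its values are positive operators, so the traces of their pairwise products are nonnegative. This allows a pointwise bound on the autocorrelation to be inserted directly.

We split the autocorrelation into a multiplier of size $N^{-1}$ and a kernel much smaller than $L^{-1}$. For $\lfloor n^c\rfloor$, this splitting appears after Poisson summation, as the diagonal and the off-diagonal part of a square. Estimating the latter term by term gives $c<4/3$. Heath-Brown's derivative test \cite{HB} then gives $c<39/29$.

For random sequences with $\alpha\geq1/2$, most integers are not differences of two terms of the block, and the pointwise bound fails. We instead sample the function at about $L/N^2$ points. For $\alpha<2/3$ there are few enough samples for a union bound. Passing to small random subsets is a familiar device in the study of random Cayley graphs; see \cite{Alo}. The tail bound that we use is the disjointness argument of Erd\H os and Tetali \cite{ET}.

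\subsection{Organization of the paper}
Section \ref{sec:crit} proves a general weak type $(1,1)$ criterion. Section \ref{sec:det} verifies it for the deterministic sequences, and Section \ref{sec:rand} for the random ones. Section \ref{sec:erg} contains the ergodic applications. The standard results that we quote are stated in Appendix \ref{app}.

\medskip
\emph{Notation.} We write $X\lesssim Y$ if $X\leq CY$, with $C$ depending only on the fixed data, and $X\approx Y$ if also $Y\lesssim X$. We put $\ee(t)=e^{2\pi it}$, $\wh\nu(\theta)=\sum_m\nu(m)\ee(-m\theta)$ and $\tilde\nu(m)=\nu(-m)$. The distance from $t$ to $\Z$ is $\|t\|$.

\section{A criterion for weak $(1,1)$ boundedness}\label{sec:crit}

Fix $\rho>1$, $C_0\geq1$, and $\varepsilon_j\geq0$ with $\sum_j\varep{}_j<\infty$.\footnotemark[0]\addtocounter{footnote}{0}
\end{document}
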